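\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mth}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title[Universality at singular boundary points]
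{Universality of random normal matrix processes at singular boundary points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the microscopic limits of normal matrix ensembles near cusps and double points of the droplet. For every value of the zooming parameter, and for free boundaries as well as hard edges, we prove convergence to the translation invariant point fields conjectured by Ameur, Kang, Makarov and Wennman. Closer to the singularity, an anisotropic scaling gives the sine process. At the singular point itself it gives a point field which depends only on the order of tangency and the boundary condition; for a free boundary this is the corresponding critical process of Hermitian matrix theory. The method also covers crossing points, and regular boundary points for potentials which are merely $C^2$-smooth.
\end{abstract}

\maketitle

The eigenvalues $\{\zeta_j\}_1^n$ of a random normal matrix in a potential $Q$ have a joint law proportional to
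\[
\prod_{j<k}|\zeta_j-\zeta_k|^2\prod_{j=1}^n e^{-nQ(\zeta_j)}\1_E(\zeta_j)\,dA(\zeta_j).
\]
For large $n$ they fill out a compact set $S$, the droplet. One speaks of a \emph{free boundary} if $E=\C$ and of a \emph{hard edge} if $E=S$.

Ameur, Kang, Makarov and Wennman \cite{AKMW} studied this system near a cusp or a double point of $\partial S$. They magnified it about a moving point, chosen so that the rescaled droplet tends to a strip of width $2T$. For a free boundary and large $T$ they proved that the subsequential limits are nontrivial, and for both boundary conditions they conjectured an explicit formula for the limit.

We prove both conjectures, for all $T>0$. We then let the moving point go all the way to the singularity, and find the scaling limit at every stage of the approach.

\subsection*{Notational conventions}
We put $\Delta=\partial\dbar$, $dA=dx\,dy/\pi$ and $\br z=1+|z|$. Open discs are written $D(p;r)$, and $\Pol(k)$ is the space of holomorphic polynomials of degree at most $k$. The Riesz measure of a subharmonic function $\phi$ is $\Delta\phi\,dA$; thus $U^\tau(z)=\int\log|z-w|^2\,d\tau(w)$ has Riesz measure $\tau$. A cocycle is a function $g(z)\overline{g(w)}$ with $g$ continuous and $|g|=1$. Convergence of sets means convergence of their indicator functions in $L^1_{\loc}$, and convergence of measures is tested against continuous functions of compact support. The letters $C$ and $c_0$ denote positive constants independent of $n$.

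\section{Introduction and main results}

\subsection{Potential, droplet and boundary conditions}
In the free boundary case, $Q:\C\to\R\cup\{+\infty\}$ is lower semicontinuous, finite on some open set, and satisfies $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$. The droplet $S$ is the support of the equilibrium measure $\sigma$. Throughout, $Q$ is assumed to be $C^2$-smooth in a neighbourhood of $S$. Then (see \cite{HM,ST})
\begin{equation}\label{drop}
d\sigma=\Delta Q\,\1_S\,dA,\qquad S=\supp\sigma,\qquad \check Q=Q\ \text{ on } S,
\end{equation}
where $\check Q=U^\sigma+\text{const.}$ is the obstacle function, and $\check Q\le Q$ a.e.\ on $\C$.

In the hard edge case, $S$ may be any \emph{local droplet}. This means that $S$ is compact, $Q$ is $C^2$-smooth near $S$, and \eqref{drop} holds with a probability measure $\sigma$. In both cases
\[
u:=Q-\check Q\ge0\qquad\text{a.e.\ on }E.
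\]

Let $\bfK_n$ be the reproducing kernel of the space $e^{-nQ/2}\Pol(n-1)$ with the norm of $L^2(E,dA)$. Its restriction to $E\times E$ is a correlation kernel of the determinantal process $\{\zeta_j\}_1^n$.

\subsection{Ordinary singular points}
Suppose that $Q$ is real-analytic near $p\in\partial S$ and that $\Delta Q(p)>0$. By Sakai's theorem \cite{Sa}, $p$ is a regular point, a conformal cusp or a double point. In the last two cases it is called an \emph{ordinary singular point}. After a translation and a rotation we have $p=0$ and, near the origin,
\begin{equation}\label{normal}
S=\{\xi+i\eta;\ \xi\in\Lambda,\ |\eta-\beta(\xi)|\le b(\xi)\},\qquad b(\xi)=a|\xi|^\alpha(1+O(\xi)),
\end{equation}
see Section \ref{local}. Here $a>0$, the functions $\beta$ and $b/|\xi|^\alpha$ are real-analytic, $\beta(0)=\beta'(0)=0$, and
\begin{align*}
\Lambda&=\R,&\alpha&\in\{2,4,6,\dots\}&&\text{at a double point},\\
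\Lambda&=[0,\infty),&\alpha&\in\{\tfrac32,\tfrac52,\tfrac72,\dots\}&&\text{at a cusp}.
\end{align*}
A $(\nu,2)$-cusp with $\nu$ odd has $\alpha=\nu/2$. We put
\[
r_n=\frac1{\sqrt{n\Delta Q(p)}},\qquad \kappa=\frac{2a\Delta Q(p)}\pi .
\]
The mass of $\sigma$ per unit length in the $\xi$-direction is then asymptotic to $\kappa|\xi|^\alpha$.

\subsection{Special functions}
Let $G(z,w)=e^{z\bar w-|z|^2/2-|w|^2/2}$ and $\gamma(z)=e^{-z^2/2}/\sqrt{2\pi}$. With an interval $I\subset\R$ we associate the entire functions
\[
F_I(z)=\int_I\gamma(z-t)\,dt,\qquad H_I(z)=\int_I\frac{\gamma(z-t)}{F_I(t)}\,dt,
\]
and the kernel
\[
K^I(z,w)=\begin{cases}G(z,w)F_I(z+\bar w)&\text{for a free boundary},\\ G(z,w)H_I(z+\bar w)&\text{for a hard edge}.\end{cases}
\]

\subsection{Limiting kernels in a strip}
Given points $p_n\to p$ and angles $\theta_n$, we rescale by
\begin{equation}\label{resc}
\zeta=p_n+e^{i\theta_n}r_nz,\qquad K_n(z,z')=r_n^2\,\bfK_n(\zeta,\zeta').
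\end{equation}

Let $p$ be an ordinary singular point and fix $T>0$. Following \cite{AKMW}, let $p_n$ be a point closest to $p$ among the points of $S$ at distance $Tr_n$ from $\partial S$; at a double point either of the two sides may be used. Let $e^{i\theta_n}$ tend to a unit normal of $\partial S$ at $p$.

For a free boundary, Theorems 2--4 of \cite{AKMW} say that each limiting $1$-point function is positive if $T$ is large, and that it equals $F_I(2\re z)$ for some $I\subset[-2T,2T]$ provided that it is translation invariant. Our first theorem settles the two conjectures made there.

\begin{mth}\label{T1}
Let $p$ be an ordinary singular point on a free boundary or on a hard edge. For every $T>0$ there are cocycles $c_n$ such that
\[
c_nK_n\to K^{[-2T,2T]}\qquad\text{locally uniformly on }\C^2 .
\]
\end{mth}

This is a consequence of the next result, in which neither analyticity of $Q$ nor regularity of $\partial S$ is assumed.

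\begin{mth}\label{T2}
Let $p_n\to p\in S$, where $\Delta Q(p)>0$. Suppose that the droplets rescaled by \eqref{resc} converge to $\Sigma_J=\{z;\ \re z\in J\}$, where $J$ is a closed interval of positive length, bounded or not. Then, for either boundary condition, there are cocycles $c_n$ such that $c_nK_n\to K^{2J}$ locally uniformly on $\C^2$.
\end{mth}

\begin{rems}
(i) To our knowledge, Theorem \ref{T1} was previously known in one model. Kr\"uger, Lee and Yang \cite{KLY} used Riemann--Hilbert analysis to treat the free boundary double point of the Ginibre potential with an inserted point charge. The free boundary kernel first arose for almost-Hermitian matrices \cite{FKS}; see \cite{A,AB} for universality in that setting.

(ii) At a regular boundary point, $J=(-\infty,0]$. The free boundary limit is then due to Hedenmalm and Wennman \cite{HW}. Cronvall and Wennman \cite{CW} extended it to disconnected droplets and proved the hard edge limit, assuming that $Q$ is real-analytic, that all of $\partial S$ is regular, and that $u>0$ off $S$. Theorem \ref{T2} removes these three assumptions.
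\end{rems}

\subsection{Limiting kernels at the singular point}
The point $p_n$ of Theorem \ref{T1} lies at a distance of order $n^{-1/(2\alpha)}$ from $p$. Closer to $p$ the scaling \eqref{resc} is no longer the right one; for a free boundary and $p_n=p$ its limit vanishes \cite[Theorem 1]{AKMW}. We shall use different scales along and across the droplet.

Given $\xi_n\in\Lambda$ and $\ell_n>0$, define coordinates $(x,y)$ near $p=0$ by
\begin{equation}\label{aniso}
\xi=\xi_n+\ell_nx,\qquad
\eta=\begin{cases}\beta(\xi)+r_ny/2&\text{for a free boundary},\\ \beta(\xi)+b(\xi)y&\text{for a hard edge}.\end{cases}
\end{equation}
Let $R_{n,k}$ be the $k$-point function of the system $\{(x_j,y_j)\}$ with respect to $dx\,dy$. Put $\omega=\gamma$ for a free boundary and $\omega=\frac12\1_{[-1,1]}$ for a hard edge.

\begin{mth}\label{T3}
Let $0$ be an ordinary singular point. Suppose that $n^{1/(\alpha+1)}|\xi_n|\to\infty$ and $n^{1/(2\alpha)}\xi_n\to0$, and take $\ell_n=1/(\kappa n|\xi_n|^\alpha)$. Then for each $k$, in $L^1_{\loc}$,
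\[
R_{n,k}\to\det\Big(\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Big)_{i,j=1}^k\ \prod_{j=1}^k\omega(y_j).
\]
\end{mth}

The limit at the singular point is described by a space of entire functions.

\begin{defn}
For a subharmonic function $\phi$ and a positive measure $\mu$ on $\C$, let $\calH(\phi,\mu)$ be the space of entire functions $f\in L^2(\mu)$ such that $|f|^2e^{-\phi}=O(\br z^m)$ for some $m$. It is given the inner product of $L^2(\mu)$.
\end{defn}

We need the functions
\[
\phi^\alpha(re^{i\theta})=\frac{2\pi}{\alpha+1}\,r^{\alpha+1}\sin\big((\alpha+1)|\theta|\big),\qquad|\theta|\le\pi .
\]
The Riesz measure of $\phi^\alpha$ is $|x|^\alpha\1_\Lambda(x)\,dx$, carried by the real axis. Put $\lambda(x)=1$ for a free boundary and $\lambda(x)=|x|^\alpha\1_\Lambda(x)$ for a hard edge.

\begin{mth}\label{T4}
Let $0$ be an ordinary singular point, and take $\xi_n=0$, $\ell_n=(\kappa n)^{-1/(\alpha+1)}$. The space $\calH(\phi^\alpha,\lambda\,dx)$ has a reproducing kernel $L^\alpha$ with $L^\alpha(0,0)>0$, and for each $k$, in $L^1_{\loc}$,
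\[
R_{n,k}\to\det\big(L^\alpha(x_i,x_j)\big)_{i,j=1}^k\ \prod_{j=1}^k\lambda(x_j)\,\omega(y_j).
\]
For a free boundary we have moreover
\[
\bfK_n(0,0)\sim L^\alpha(0,0)\sqrt{2\pi n\Delta Q(0)}\,(\kappa n)^{1/(\alpha+1)}.
\]
\end{mth}

\begin{rems}
(i) The free boundary kernel $L^\alpha$ is also the limiting kernel of a Hermitian ensemble whose density vanishes like $|x|^\alpha\1_\Lambda(x)$, see Proposition \ref{herm}. Hence, up to normalization, $L^2$ is the Painlev\'e II kernel of \cite{BI,CK}, and at a cusp $L^\alpha$ is the kernel from the Painlev\'e I hierarchy of \cite{CV,DDL}, with all deformation parameters equal to zero.

(ii) In their model, Kr\"uger, Lee and Yang \cite{KLY} discovered the anisotropic scaling and the Painlev\'e II kernel, including its double scaling deformation. They obtained the sine kernel at distances $n^{-\tau}$ with $1/4<\tau<3/10$, and expected it for $3/10\le\tau<1/3$ as well. For the critical potential, this is confirmed by Theorem \ref{T3}.

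(iii) The list is complete. Let $p_n\in S$ be any sequence tending to $0$, let $\xi_n=\re p_n$, and pass to a subsequence. If $b(\xi_n)/r_n$ stays away from $0$, then Theorem \ref{T2} applies. Otherwise we are in the situation of Theorem \ref{T3} or, up to a translation, of Theorem \ref{T4}.
\end{rems}

\subsection{Crossing points}
We can also treat points of a free boundary where $\Delta Q$ vanishes, if the droplet has a tangent cone there. Suppose that $Q$ is real-analytic near $0\in S$ and write
\[
Q=\re P+Q_0+O(|\zeta|^{d+1}),
\]
where $P$ is a holomorphic polynomial and $Q_0$ is a non-harmonic homogeneous polynomial of degree $d$. We allow a charge $c>-1$ at the origin, that is, we replace $e^{-nQ}$ by $|\zeta|^{2c}e^{-nQ}$.

\begin{mth}\label{T5}
Suppose that $tS$ converges, as $t\to+\infty$, to a closed cone $\Sigma$ with nonempty interior. Then there is a unique continuous function $\phi$ with $\Delta\phi=\Delta Q_0\1_\Sigma$ and $\phi=Q_0$ on $\Int\Sigma$. The space $\calH(\phi,|z|^{2c}e^{-Q_0}dA)$ has a reproducing kernel $L$. After the rescaling $z=n^{1/d}\zeta$, the correlation kernels converge, up to cocycles and locally uniformly for $z,w\ne0$, to
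\[
L(z,w)\,|zw|^c\,e^{-Q_0(z)/2-Q_0(w)/2}.
\]
\end{mth}

For the lemniscate ensemble of \cite{AKMW} one has $Q_0=|z|^{2k}$, $\Sigma=\{\re z^k\ge0\}$ and $\phi=|z|^{2k}-2\min(\re z^k,0)^2$. Byun, Lee and Yang \cite{BLY} have studied that model by means of the Painlev\'e IV equation. Theorem \ref{T5} shows that the limit depends only on $Q_0$, $\Sigma$ and $c$. We do not attempt to classify the boundary points where $\Delta Q=0$, and none of our theorems gives a rate of convergence.

\subsection{Plan of the paper}
Section \ref{obst} contains the facts we need about the obstacle function. In Section \ref{conv} we prove a general convergence theorem for reproducing kernels. Theorems \ref{T1} and \ref{T2} are deduced from it in Section \ref{strip}, and Theorems \ref{T3}--\ref{T5} in Section \ref{tip}.

Several ideas are borrowed. The normal families argument is from \cite{AKM}. Limiting kernels were identified through spaces of entire functions by Lubinsky \cite{Lu}, and the Paley--Wiener argument in Lemma \ref{PW} adapts that of \cite{CW} for a half-plane. H\"ormander estimates with the weight $n\check Q$ are standard in the bulk \cite{AHM,Be}. The main new point is that they can be used at the boundary too, although $\Delta\check Q=0$ outside $S$: the loss is only a power of the \emph{rescaled} variable, and rapidly decreasing functions are dense in the limiting space.

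\section{Asymptotics of the obstacle function}\label{obst}

\subsection{Regularity}
The following fact is known (cf.\ \cite{ALS,HM}). We include a short proof which covers local droplets.

\begin{lem}\label{C11}
The gradient of $\check Q$ is Lipschitz continuous on $\C$, and $\nabla u=0$ on $S$.
\end{lem}

\begin{proof}
The function $\Theta=\partial\check Q$ is the Cauchy transform of a bounded function supported in $S$. So it is holomorphic off $S$, vanishes at infinity, and has modulus of continuity $O(t\log\frac1t)$. Since $u=0$ on $S$, we have $\nabla u=0$ at the Lebesgue density points of $S$, and these are dense in $S=\supp\sigma$. Thus $\Theta=\partial Q$ on $S$, and $\Theta|_S$ has a Lipschitz constant $C$.

For $\zeta_0\in S$, consider
\[
\zeta\mapsto\max\Big\{\log C,\ \log\Big|\frac{\Theta(\zeta)-\Theta(\zeta_0)}{\zeta-\zeta_0}\Big|\Big\}.
\]
This function is continuous on $\C\setminus\{\zeta_0\}$, subharmonic off $S$, and takes its least value $\log C$ on $S\setminus\{\zeta_0\}$ and near infinity. Hence it is subharmonic on $\C\setminus\{\zeta_0\}$. It is $o(\log\frac1{|\zeta-\zeta_0|})$ at $\zeta_0$, so the singularity is removable and the function is constant. Therefore $|\Theta(\zeta)-\Theta(\zeta_0)|\le C|\zeta-\zeta_0|$ whenever one of the two points lies in $S$. With this in hand, the same argument applies to $\zeta_0\notin S$.
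\end{proof}

\subsection{Expansion at an ordinary singular point}\label{local}
We first verify \eqref{normal}. At a double point, $S$ lies between two distinct tangent analytic arcs $\eta=\beta(\xi)\pm b(\xi)$, and $b\ge0$ has a zero of even order. The maps
\[
\Phi_\pm(t)=t+i\beta(t)\pm ib(t)
\]
take small upper and lower half-discs, respectively, onto the two parts of $S^c$ near $0$.

At a cusp, the part of $S^c$ near $0$ is the conformal image of an upper half-disc under a map $\Phi$ which is analytic at $0$, with $\Phi(0)=\Phi'(0)=0$. Univalence gives $\Phi''(0)\ne0$. After a rotation and a real-analytic change of parameter we may assume that $\re\Phi(t)=t^2$ and $\im\Phi(t)=O(t^3)$ for real $t$. Splitting $\im\Phi$ into its even and odd parts, we get
\[
\Phi(t)=t^2+i\beta(t^2)+iat^{2\alpha}(1+O(t^2)),
\]
with $2\alpha\ge3$ odd. The odd part is not identically zero, since $S$ has positive area near $0$, and $a>0$ by univalence. This gives \eqref{normal}.

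Let $\Gamma$ be the arc $\eta=\beta(\xi)$, where $\xi$ ranges over a full neighbourhood of $0$. By the Cauchy--Kovalevskaya theorem there is a harmonic function $h$ near $0$ which agrees with $Q$ to first order along $\Gamma$. Hence
\begin{equation}\label{Qh}
Q-h=Y(\zeta)\,(\eta-\beta(\xi))^2,\qquad Y(0)=2\Delta Q(0),
\end{equation}
where $Y$ is real-analytic.

\begin{lem}\label{exp}
The function $v=\check Q-h$ satisfies $|\nabla v(\zeta)|\le C|\zeta|^\alpha$ near $0$. If $\zeta\to0$ in $S^c$ with $\pm(\eta-\beta(\xi))>0$, then
\[
\partial v(\zeta)=\mp i\pi\kappa\,\zeta^\alpha(1+o(1)),\qquad\text{where}\quad\pm\arg\zeta\in(-\tfrac\pi2,\tfrac{3\pi}2).
\]
\end{lem}

\begin{proof}
By Lemma \ref{C11} and \eqref{Qh}, we have on $S$
\[
\partial v=\partial(Q-h)=-2i\Delta Q(0)(\eta-\beta(\xi))(1+O(|\zeta|)).
\]
This gives the gradient bound on $S$. At a cusp, $\partial v\circ\Phi$ is holomorphic in the upper half-disc and continuous up to the diameter. There it equals the real-analytic function $\partial(Q-h)\circ\Phi$. So it continues analytically to a neighbourhood of $0$, and the formula
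\[
\partial v(\Phi(t))=-i\pi\kappa\,t^{2\alpha}(1+O(t))
\]
extends from real to complex $t$. Since $\Phi(t)\sim t^2$, $0<\arg t<\pi$ and $2\alpha$ is odd, both assertions follow. At a double point we find in the same way that $\partial v(\Phi_\pm(t))=\mp i\pi\kappa\,t^\alpha(1+O(t))$.
\end{proof}

\section{A convergence theorem for reproducing kernels}\label{conv}

\subsection{Statement}
Let $\phi_n$ be locally Lipschitz subharmonic functions on $\C$ with Riesz measures $\sigma_n$. Let $\mu_n$ be positive measures and put $\nu_n=e^{\phi_n}\mu_n$. Denote by $\calP_n$ the space of entire functions $f$ such that $|f|^2e^{-\phi_n}\to0$ at infinity. We assume that $\calP_n$ is finite-dimensional and embeds in $L^2(\mu_n)$, and we write $L_n$ for its reproducing kernel. Consider the following conditions.

\smallskip
(A) $\phi_n\to\phi$ locally uniformly and $\mu_n\to\mu$. The Riesz measure of $\phi$ has infinite mass, and $\supp\mu$ has an accumulation point in $\C$.

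\smallskip
(B) There are $C$ and $N\ge1$ such that, for all large $n$, all $z$ and $0<r\le1$,
\begin{align}
|\nabla\phi_n(z)|&\le C\br z^N\qquad\text{(a.e.)},\tag{B1}\\
\nu_n(D(z;1))&\le C\br z^N,\tag{B2}\\
\sigma_n(D(z;r))&\le C(\br z/r)^N\,\nu_n(D(z;2r)).\tag{B3}
\end{align}

(C) For every $m$, each $f\in\calH(\phi,\mu)$ is a limit, pointwise and in $L^2(\mu)$, of entire functions $g$ satisfying $|g|^2e^{-\phi}=O(\br z^{-m})$.

\begin{thm}\label{main}
If \textup{(A)}, \textup{(B)} and \textup{(C)} hold, then $\calH(\phi,\mu)$ has a reproducing kernel $L$, and $L_n\to L$ locally uniformly on $\C^2$.
\end{thm}

Conditions (A) and (B) are assumed in the three lemmas of this section. By (B1), $\phi_n$ has bounded oscillation on $D(z;\br z^{-N})$. Hence every entire $f$ satisfies
\begin{equation}\label{mean}
|f(z)|^2e^{-\phi_n(z)}\le C\br z^{2N}\int_{D(z;1)}|f|^2e^{-\phi_n}\,dA .
\end{equation}
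Integrating by parts against a cut-off function, we also get from (B1) that
\begin{equation}\label{mass}
\sigma_n(D(z;r))\le Cr\br z^N,\qquad 0<r\le1 .
\end{equation}
Both estimates hold for the limit $\phi$ as well.

\subsection{An a priori estimate}

\begin{lem}\label{apr}
Let $M=N^2+4N+3$. For large $n$ and all $f\in\calP_n$,
\[
|f(z)|^2e^{-\phi_n(z)}\le C\br z^M\int|f|^2\,d\mu_n,\qquad z\in\C .
\]
\end{lem}

\begin{proof}
Otherwise there are, along a subsequence, functions $f_n\in\calP_n$ such that
\[
W_n(z)=|f_n(z)|^2e^{-\phi_n(z)}\max(1,|z|)^{-M}
\]
has maximum $1$, attained at a point $z_n$, while $\eps_n=\int|f_n|^2d\mu_n\to0$. The $f_n$ form a normal family, and each limit vanishes on $\supp\mu$. So $f_n\to0$ locally uniformly. For large $n$, the bounded open set $\Omega_n=\{W_n>1/2\}$ therefore lies in $\{|z|>2\}$. We shall show that $\tau_n=\sigma_n|_{\Omega_n}$ is too small to allow $W_n$ to reach the value $1$.

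Cauchy's estimate on $D(z;\br z^{-N})$ and (B1) give $|\nabla W_n(z)|\le C\br z^N$. For $w\in\Omega_n$ we thus have $W_n\ge1/4$ on $D(w;2r_w)$, where $r_w=c_0\br w^{-N}$. Hence $\nu_n(D(w;2r_w))\le C\eps_n\br w^{-M}$, and by (B3)
\[
\sigma_n(D(w;r_w))\le C\eps_n\br w^{N^2+N-M}.
\]
The set $\Omega_n\cap D(z;1)$ is covered by $O(\br z^{2N})$ such discs. This proves the first of the estimates
\begin{equation}\label{small}
\tau_n(D(z;1))\le C\eps_n\br z^{-N-3},\qquad\tau_n(D(z;r))\le C\sqrt{\eps_nr}\quad(r\le1).
\end{equation}
The second is the geometric mean of the first and \eqref{mass}.

Let $\mathcal G(z,w)=\log\big|\frac{1-z\bar w}{z-w}\big|^2$. For $|z|,|w|>2$ we have
\[
0\le\mathcal G(z,w)\le C\log\br w+2\log^+\frac1{|z-w|},
\]
because $|z-w|\le|1-z\bar w|\le|w|^2+|w||z-w|$. Since $f_n$ has no zeros in $\Omega_n$, the function $\log(2W_n)-\int\mathcal G(\cdot,w)\,d\tau_n(w)$ is harmonic there. Its upper limits on $\partial\Omega_n$ are nonpositive. By the maximum principle and \eqref{small},
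\[
\log2\le\int\mathcal G(z_n,w)\,d\tau_n(w)\le C\int\log\br w\,d\tau_n(w)+2\int_0^1\tau_n(D(z_n;r))\frac{dr}r\le C\sqrt{\eps_n}.
\]
This is a contradiction.
\end{proof}

\subsection{A $\dbar$-estimate with polynomial loss}
We use H\"ormander's theorem in the following form \cite[Theorem 4.4.2]{Ho}. If $\psi$ is subharmonic on $\C$ and $\int|F|^2e^{-\psi}dA<\infty$, then $\dbar s=F$ has a solution with
\[
\int|s|^2e^{-\psi}(1+|z|^2)^{-2}\,dA\le\int|F|^2e^{-\psi}\,dA .
\]
By removing part of the Riesz measure we can gain any prescribed power of $\br z$; compare \cite{RS} for a single weight of infinite Riesz mass.

\begin{lem}\label{dbar}
Let $m\ge0$. For all large $n$ and all $F\in C_0^\infty(\C)$, the equation $\dbar s=F$ has a solution with
\[
\int|s|^2e^{-\phi_n}\br z^m\,dA\le C_m\int|F|^2e^{-\phi_n}\br z^{m+4}\,dA .
\]
The same holds with $\phi$ in place of $\phi_n$.
\end{lem}

\begin{proof}
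By (A), some fixed disc has $\sigma_n$-mass greater than $(m+4)/2$ for all large $n$. Let $\tau_n\le\sigma_n$ be a measure of mass $(m+4)/2$ on that disc. By \eqref{mass},
\[
U^{\tau_n}(z)=(m+4)\log\br z+O(1)
\]
uniformly in $z$ and $n$. Apply H\"ormander's theorem to the subharmonic function $\psi=\phi_n-U^{\tau_n}$. The proof for $\phi$ is the same.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Lemma \ref{apr} says that $L_n(z,z)\le C\br z^Me^{\phi_n(z)}$. As $|L_n(z,w)|^2\le L_n(z,z)L_n(w,w)$, the kernels form a normal family of functions of $(z,\bar w)$. We pass to a subsequence along which $L_n\to L$. The identity $\int|L_n(\cdot,w)|^2d\mu_n=L_n(w,w)$ gives $\int|L(\cdot,w)|^2d\mu\le L(w,w)$. Hence $L(\cdot,w)\in\calH(\phi,\mu)$. A space has at most one reproducing kernel, so it only remains to prove that
\begin{equation}\label{rep}
f(w)=\int f(z)\,\overline{L(z,w)}\,d\mu(z),\qquad f\in\calH(\phi,\mu).
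\end{equation}

Put $m=3N+3$. By (C) we may assume that $|f|^2e^{-\phi}=O(\br z^{-m-7})$. Let $R_n\to\infty$ so slowly that $|\phi_n-\phi|\le1$ on $D(0;R_n+1)$. Take smooth cut-off functions $\chi_n$ supported in this disc, with $\chi_n=1$ on $D(0;R_n)$ and $|\nabla\chi_n|\le2$. Lemma \ref{dbar} provides $s_n$ with $\dbar s_n=f\,\dbar\chi_n$ and
\[
\int|s_n|^2e^{-\phi_n}\br z^m\,dA\le C\int_{|z|>R_n}|f|^2e^{-\phi}\br z^{m+4}\,dA\to0 .
\]
The functions $f_n=\chi_nf-s_n$ are entire, they converge locally uniformly to $f$, and $\int|f_n|^2e^{-\phi_n}\br z^mdA\le C$. By \eqref{mean},
\[
|f_n|^2e^{-\phi_n}\le C\br z^{-N-3}.
\]
In particular $f_n\in\calP_n$, so
\[
f_n(w)=\int f_n(z)\,\overline{L_n(z,w)}\,d\mu_n(z).
\]
Moreover, (B2) gives $\int_{|z|>R}|f_n|^2d\mu_n\le C/R$. By the Cauchy--Schwarz inequality, the set $|z|>R$ contributes $O(R^{-1/2})$ to the last displayed integral, uniformly in $n$. We can therefore let $n\to\infty$, and \eqref{rep} follows. \qed

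\subsection{Homogeneous limits}

\begin{lem}\label{hom}
Suppose that $d\mu=e^{-q}d\mu_*$, where $\phi$ and $q$ are continuous and positively homogeneous of the same degree $d>0$, and $\mu_*$ is a homogeneous measure. If $\phi\le q$ on $\supp\mu_*$, then \textup{(C)} holds and $L(0,0)>0$.
\end{lem}

\begin{proof}
Let $\chi\in C_0^\infty(\C)$ equal $1$ near $0$, and solve $\dbar s=z^{-1}\dbar\chi$ by Lemma \ref{dbar} for $\phi$. The function $g=\chi-zs$ is entire and $g(0)=1$. By \eqref{mean} we can arrange that $|g|^2e^{-\phi}=O(\br z^{-m})$ with $m$ as large as we please. In particular $g\in\calH(\phi,\mu)$, by (B2).

For $f\in\calH(\phi,\mu)$ and $0<t<1$, put
\[
f_t(z)=f(tz)\,g(t'z),\qquad t'=(1-t^d)^{1/d}.
\]
Since $\phi(z)=\phi(tz)+\phi(t'z)$, the function $|f_t|^2e^{-\phi}$ has any prescribed polynomial decay when $m$ is large enough. Similarly,
\[
(f_te^{-q/2})(z)=(fe^{-q/2})(tz)\cdot(ge^{-q/2})(t'z).
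\]
As $t\to1$, the first factor tends to $fe^{-q/2}$ in $L^2(\mu_*)$, by continuity of dilations. The second factor is uniformly bounded on the cone $\supp\mu_*$ and tends pointwise to $1$. This proves (C). Finally, $L(0,0)>0$ because $g(0)\ne0$.
\end{proof}

\subsection{Application to weighted polynomials}
Given an affine change of variable $\zeta=\zeta(z)$, a holomorphic polynomial $P$ and a number $A_n>0$, all of which may depend on $n$, we put
\begin{equation}\label{dict}
\begin{gathered}
Q_n(z)=n(Q-\re P)(\zeta),\qquad\phi_n(z)=n(\check Q-\re P)(\zeta),\\
d\mu_n(z)=A_n^{-1}e^{-Q_n(z)}\1_E(\zeta)\,dA(\zeta).
\end{gathered}
\end{equation}
Then $\sigma_n$ is the image of $n\sigma$, and $d\nu_n=A_n^{-1}e^{-nu}\1_E\,dA(\zeta)$. We write $S_n$ for the image of $S$ in the $z$-plane. Since $\check Q=\log|\zeta|^2+O(1)$ at infinity, Liouville's theorem shows that $\calP_n=e^{-nP/2}\Pol(n-1)$. Thus, up to a cocycle,
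\begin{equation}\label{KL}
A_n\bfK_n(\zeta,\zeta')=L_n(z,z')\,e^{-Q_n(z)/2-Q_n(z')/2}.
\end{equation}

\section{Point fields in a strip: Proof of Theorems \ref{T1} and \ref{T2}}\label{strip}

\subsection{The limiting space}
Write $z=x+iy$ and $I=2J$. Let $X=\R$ for a free boundary and $X=J$ for a hard edge, and put
\[
\phi_J(z)=2x^2-2\dist(x,J)^2=\sup_{t\in I}\,(2tx-t^2/2),\qquad d\mu=e^{-2x^2}\1_X(x)\,dA .
\]
Note that $\Delta\phi_J=\1_{\Sigma_J}$, that $F_\R=1$, and that $F_{2X}$ is bounded away from zero on $I$.

\begin{lem}\label{PW}
The space $\calH(\phi_J,\mu)$ satisfies \textup{(C)} and has the reproducing kernel
\[
L(z,w)=e^{(z+\bar w)^2/2}\int_I\frac{\gamma(z+\bar w-t)}{F_{2X}(t)}\,dt .
\]
\end{lem}

\begin{proof}
For $g\in L^2(I,e^{t^2/2}dt)$, the function
\begin{equation}\label{lap}
f(z)=\int_Ie^{tz}g(t)\,dt
\end{equation}
is entire, and $|f(z)|^2\le C\int_Ie^{2tx-t^2/2}dt\le Ce^{\phi_J(z)}$. Plancherel's theorem on vertical lines gives
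\begin{equation}\label{norm}
\int|f|^2d\mu=2\int_X\int_I|g(t)|^2e^{2tx-2x^2}\,dt\,dx=\sqrt{2\pi}\int_I|g(t)|^2e^{t^2/2}F_{2X}(t)\,dt .
\end{equation}
So $f\in\calH(\phi_J,\mu)$.

Conversely, let $f\in\calH(\phi_J,\mu)$. For $\eps>0$, the integral
\[
g_\eps(t)=\frac1{2\pi}\int_\R f(z)\,e^{\eps z^2-tz}\,dy
\]
is independent of $x$, by Cauchy's theorem. If $t>t_0:=\sup I$, we take $x=\eps^{-1/2}$ and use $\phi_J\le2t_0x$ to get
\[
|g_\eps(t)|\le C\eps^{-C}e^{-(t-t_0)/\sqrt\eps}\to0\qquad(\eps\to0).
\]
Likewise $g_\eps(t)\to0$ if $t<\inf I$. For a.e.\ $x\in X$ we have $f(x+i\,\cdot)\in L^2(\R)$, and then $e^{tx}g_\eps(t)$ converges in $L^2(\R)$ to its Fourier transform. Hence there is a function $g$, vanishing off $I$, such that \eqref{lap} holds in the $L^2$-sense on almost all of these lines. By \eqref{norm}, $g\in L^2(I,e^{t^2/2}dt)$, so \eqref{lap} holds everywhere.

It is now clear from \eqref{norm} that evaluation at $w$ is represented by $g(t)=e^{t\bar w}\gamma(t)/F_{2X}(t)$, which gives the formula for $L$. If $g\in C_0^\infty(\Int I)$, repeated integration by parts in \eqref{lap} shows that $|f|^2e^{-\phi_J}=O(\br z^{-m})$ for all $m$. Such $g$ are dense, so (C) holds.
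\end{proof}

\subsection{Proof of Theorem \ref{T2}}
We use \eqref{dict} with the rescaling \eqref{resc} and $A_n=r_n^2$. Choose the quadratic polynomial $P$ so that the second order Taylor polynomial of $Q_n$ at $0$ is $2x^2\Delta Q(p_n)/\Delta Q(p)$. Then $P''$ is bounded in $n$, and $Q_n\to2x^2$ in $C^2$ on compact sets. It follows that $\mu_n\to\mu$.

By Lemma \ref{C11}, the second derivatives of $\phi_n$ are uniformly bounded on $\C$, and $\phi_n$ agrees with $Q_n$ to first order on $S_n$. Since $S_n$ meets a fixed disc, $\phi_n(0)$ is bounded and $|\nabla\phi_n|\le C\br z$. This is (B1), and it shows that the $\phi_n$ form a normal family. Any limit $\phi$ satisfies $\Delta\phi=\1_{\Sigma_J}$, and $\phi=2x^2$ on $\Sigma_J$. Thus $\phi-\phi_J$ is harmonic and vanishes on an open set, so $\phi=\phi_J$. This proves (A).

We have $\1_{S_n}dA\le d\nu_n\le dA$ and $d\sigma_n\le C\1_{S_n}dA$ in the $z$-plane, which gives (B2) and (B3). By Theorem \ref{main} and \eqref{KL}, $K_n$ converges up to cocycles to $L(z,w)e^{-(\re z)^2-(\re w)^2}$, with $L$ as in Lemma \ref{PW}. Since
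\[
e^{(z+\bar w)^2/2-(\re z)^2-(\re w)^2}=G(z,w)\,e^{i\im(z^2-w^2)/2},
\]
the limit is $K^{2J}$ times a cocycle. \qed

\subsection{Proof of Theorem \ref{T1}}
The slopes of the two boundary arcs in \eqref{normal} tend to $0$ at the origin. So, as $\zeta=\xi+i\eta\to0$ in $\Int S$,
\begin{equation}\label{dist}
|\zeta|\sim|\xi|,\qquad\dist(\zeta,\partial S)\sim b(\xi)-|\eta-\beta(\xi)| .
\end{equation}
Write $p_n=\xi_n+i\eta_n$, and compare $p_n$ with a point of $\Gamma\cap S$, on the same side of $0$, at distance $Tr_n$ from $\partial S$. The minimality of $|p_n|$ gives $b(\xi_n)\le(1+o(1))Tr_n$. Then \eqref{dist} forces $b(\xi_n)\sim Tr_n$ and $\eta_n-\beta(\xi_n)=o(r_n)$. Also $|\xi_n|/r_n\to\infty$, because $\alpha>1$. Hence $S_n\to\Sigma_{[-T,T]}$, and Theorem \ref{T2} applies. \qed

\section{Point fields at the singular point}\label{tip}

\subsection{Proof of Theorems \ref{T3} and \ref{T4}}
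Put $d=\alpha+1$ and $\rho_n=\max\{|\xi_n|,(\kappa n)^{-1/d}\}$. In both theorems we have, for large $n$,
\[
\ell_n=\frac1{\kappa n\rho_n^\alpha}\le(\kappa n)^{-1/d}\le\rho_n,\qquad\eps_n:=\frac{r_n}{\ell_n}\asymp\sqrt n\,\rho_n^\alpha\to0 .
\]
In Theorem \ref{T4} the last limit holds because $\alpha>1$. We apply \eqref{dict} with
\[
\zeta=\xi_n+i\beta(\xi_n)+\ell_nz,\qquad
A_n=\begin{cases}\ell_nr_n/\sqrt{2\pi}&\text{for a free boundary},\\ r_n^2&\text{for a hard edge},\end{cases}
\]
and with a fixed polynomial $P$ such that $\re P=h+O(|\zeta|^{2\alpha+1})$. Note that $|\zeta|\le C\rho_n\br z$. In particular, $n(h-\re P)\to0$ for bounded $z$.

\smallskip
\emph{Condition} (B). Fix a small $\delta>0$. Where $|\zeta|\ge\delta$, we have $n\le C\br z^d$. There (B) follows from the crude bounds
\[
|\nabla\phi_n|\le Cn\br\zeta^{C},\qquad d\nu_n\le Cn\,dA(z),\qquad\sigma_n\le Cn\,\nu_n .
\]
So let $|\zeta|<\delta$. By Lemma \ref{exp}, $|\nabla\phi_n|\le Cn\ell_n|\zeta|^\alpha\le C\br z^\alpha$. This proves (B1), and with it \eqref{mass}. For a hard edge, $\nu_n$ and $\sigma_n$ are comparable in this region, so (B2) and (B3) follow.

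For a free boundary,
\[
d\nu_n=\sqrt{2\pi}\,\eps_n^{-1}e^{-nu}\,dA(z).
\]
Put $s=(\eta-\beta(\xi))/\ell_n$. On $\Gamma$ we have $v=-u\le0$, so Lemma \ref{exp} gives $nv\le C\br z^\alpha|s|$. By \eqref{Qh},
\[
nu=n(Q-h)-nv\ge s^2/\eps_n^2-C\br z^\alpha|s| .
\]
Thus $nu\ge s^2/(2\eps_n^2)$ when $|s|\ge2C\eps_n^2\br z^\alpha$, while $u\ge0$ for all $s$. Integration in $s$ gives (B2).

To prove (B3), we may assume that $D(z;r)$ contains a point $z_0\in S_n$. By \eqref{normal}, $S_n$ contains a curve from $z_0$ to $\partial D(z_0;r)$. Lemma \ref{C11} gives $u\le C\dist(\cdot,S)^2$, so $nu\le C$ on the $\eps_n$-neighbourhood of that curve. Therefore
\[
\nu_n(D(z;2r))\ge c_0\,\eps_n^{-1}\,r\min(r,\eps_n)\ge c_0r^2,
\]
and (B3) follows from \eqref{mass}.

\smallskip
\emph{Condition} (A). We have $\phi_n=nv+o(1)$ for bounded $z$, and $\phi_n(0)\to0$. On compact sets, $S_n$ and the image of $\Gamma$ approach the real axis, because $\rho_n^\alpha/\ell_n\asymp\eps_n^2$ and $\beta'(0)=0$. By Lemma \ref{exp}, for fixed $z$ with $\pm\im z>0$,
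\[
\partial_z(nv)=\mp i\pi(\zeta/\rho_n)^\alpha(1+o(1)).
\]
In Theorem \ref{T4}, $\zeta/\rho_n=z$, and the limit is $\partial\phi^\alpha(z)$. In Theorem \ref{T3}, $(\zeta/\rho_n)^\alpha\to1$; note that $\xi_n<0$ is possible only when $\alpha$ is even. In view of (B1), $\phi_n\to\phi$ locally uniformly, where $\phi=\phi^\alpha$ in Theorem \ref{T4} and $\phi=2\pi|\im z|$ in Theorem \ref{T3}.

Next we write $d\mu_n=\omega_n(x,y)\,dx\,dy$ in the coordinates \eqref{aniso}. We have $\re z=x$, and $\im z\to0$ uniformly for bounded $(x,y)$. For a free boundary, $dA(\zeta)=\ell_nr_n\,dx\,dy/(2\pi)$, and \eqref{Qh} gives, uniformly for bounded $z$,
\[
\omega_n(x,y)=\frac1{\sqrt{2\pi}}\,e^{-(1+o(1))y^2/2+o(1)}.
\]
For a hard edge, $dA(\zeta)=\ell_nb(\xi)\,dx\,dy/\pi$, and $Q_n=O(\eps_n^2)+o(1)$ on bounded parts of $S_n$. Hence
\[
\omega_n(x,y)=(1+o(1))\,|\xi/\rho_n|^\alpha\,\1_\Lambda(\xi)\,\omega(y).
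\]
In both cases $\omega_n$ tends to $\omega(y)$ in Theorem \ref{T3}, and to $\lambda(x)\omega(y)$ in Theorem \ref{T4}. By dominated convergence, $\mu_n$ tends to the measure $d\mu=dx$, respectively $d\mu=\lambda\,dx$, on the real axis.

\smallskip
\emph{Condition} (C). We have $v\le0$ on $\Gamma\cap E$. In the limit this gives $\phi\le0$ on $\supp\mu$. So Lemma \ref{hom} applies with $q=0$.

\smallskip
By Theorem \ref{main}, $L_n$ converges to the reproducing kernel of $\calH(\phi,\mu)$. In Theorem \ref{T3} this is the Paley--Wiener space of type $\pi$, whose kernel is the sine kernel. Both theorems now follow from the identities
\[
R_{n,k}=\det\big(L_n(z_i,z_j)\big)_{i,j=1}^k\prod_{j=1}^k\omega_n(x_j,y_j)
\]
and, when $\xi_n=0$, $\bfK_n(0,0)=A_n^{-1}L_n(0,0)$. \qed

\begin{rem}
For a cusp on a free boundary, the proof shows that $\phi^\alpha(-1)\le0$. This means that $\alpha\in\{\frac52,\frac92,\frac{13}2,\dots\}$, in agreement with the restrictions on cusps discussed in \cite{AKMW}. Cusps of the remaining orders, such as those of the deltoid, can occur only on a hard edge, where Theorems \ref{T1}, \ref{T3} and \ref{T4} cover them.
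\end{rem}

\subsection{Comparison with Hermitian ensembles}

\begin{prop}\label{herm}
Let $V$ be a real polynomial of even degree with positive leading coefficient. Suppose that its equilibrium measure on $\R$ has density $\psi(\xi)=\kappa|\xi|^\alpha\1_\Lambda(\xi)(1+o(1))$ as $\xi\to0$. Then the correlation kernel of the Hermitian ensemble with weight $e^{-nV}$, rescaled by $\xi=(\kappa n)^{-1/(\alpha+1)}x$, converges locally uniformly to the reproducing kernel of $\calH(\phi^\alpha,dx)$.
\end{prop}

\begin{proof}
Let $\check V=U^{\psi\,d\xi}+\text{const.}$ be the obstacle function, and put $v=\check V-\re V$. Then $v\le0$ on $\R$, with equality on $\supp\psi$. The function
\[
\partial v(\zeta)=\int\frac{\psi(t)\,dt}{\zeta-t}-\frac{V'(\zeta)}2
\]
has boundary values $\mp i\pi\psi$ on $\supp\psi$, and its square is a polynomial \cite{DKM}. Hence $v$ satisfies the conclusions of Lemma \ref{exp}, with $\beta=0$. As in the preceding proof, $\phi_n(z)=nv((\kappa n)^{-1/(\alpha+1)}z)$ satisfies (B1) and tends to $\phi^\alpha$.

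Take $d\mu_n=dx$, so that $L_n$ is the rescaled correlation kernel. We have $d\nu_n\le dx$, with equality on $\supp\sigma_n$, and $d\sigma_n\le C\br x^Ndx$ by \eqref{mass}. So (B2) and (B3) hold. Now apply Lemma \ref{hom} and Theorem \ref{main}.
\end{proof}

\subsection{Proof of Theorem \ref{T5}}
We use \eqref{dict} with $\zeta=n^{-1/d}z$ and the given polynomial $P$, except that we include the charge in the measure:
\[
d\mu_n=|z|^{2c}e^{-Q_n}\,dA(z),\qquad d\nu_n=|z|^{2c}e^{-nu}\,dA(z).
\]
Then $Q_n\to Q_0$ locally uniformly, $d\mu_n\to|z|^{2c}e^{-Q_0}dA$, and (B2) is clear.

Near the origin we have $u\ge0$, $u(0)=0$ and $|\Delta u|\le C|\zeta|^{d-2}$. Harnack's inequality for Poisson's equation gives $u\le C|\zeta|^d$, and the interior gradient estimate gives $|\nabla u|\le C|\zeta|^{d-1}$. This proves (B1) for $|\zeta|<\delta$. For $|\zeta|\ge\delta$ we use $n\le C\br z^d$, as before.

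The same bounds show that if $z_0\in S_n\cap D(z;r)$, then $nu\le C$ on $D(z_0;r\br z^{-d})$. The $\nu_n$-measure of this disc is at least a constant times a fixed power of $r/\br z$. So (B3) follows from \eqref{mass}.

Since $\phi_n(0)=0$, the $\phi_n$ form a normal family. Each limit $\phi$ satisfies
\[
\Delta\phi=\Delta Q_0\1_\Sigma,\qquad\phi=Q_0\ \text{ on }\Int\Sigma,\qquad\phi\le Q_0 .
\]
Two functions with the first two properties differ by a harmonic function which vanishes on an open set. So $\phi$ is unique, and $\phi_n\to\phi$. Uniqueness also gives $\phi(tz)=t^d\phi(z)$ for $t>0$. The Riesz measure of $\phi$ is nonzero and homogeneous, hence of infinite mass. Thus (A) holds, and Lemma \ref{hom} with $q=Q_0$ gives (C). An application of Theorem \ref{main} finishes the proof. \qed

\end{document}
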